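# Stable regularity for hypergraphs: the exact obstruction and Ackermann-type bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malliaris and Shelah proved that half graphs are the only obstruction to regular partitions of graphs without irregular pairs. We determine the corresponding obstruction for hypergraphs of every uniformity. It is a single sequence of configurations, which we call alternating trees. This solves a problem of Terry and Wolf and of Chernikov and Towsner. In contrast with the polynomial bounds for graphs, excluding the tree of height $n$ in uniformity at least three gives a number of parts at level $\Theta(n)$ of the Ackermann hierarchy, and this is unavoidable. We also extend the Malliaris–Pillay theorem for Keisler measures to all relations that exclude an alternating tree.

## 1. Introduction

Fix $k\ge2$. A *relation* is a map $E:X_1\times\dots\times X_k\to\{0,1\}$. A *box* is a set $Q=\prod Q_i$ with *sides* $Q_i\subseteq X_i$. For a finite box, let $d(Q)$ be the mean of $E$ on $Q$. The box is

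- *$\epsilon$-homogeneous* if $\min(d(Q),1-d(Q))\le\epsilon$;
- *$\epsilon$-regular* if $|d(B)-d(Q)|\,|B|\le\epsilon|Q|$ for all nonempty sub-boxes $B$.

Homogeneity implies regularity. A $k$-uniform hypergraph is viewed as a symmetric relation on $V^k$. An *$s$-slice* of $E$ is obtained by fixing $k-s$ arguments. A *half graph* is the binary configuration $E(x_a,y_b)=1\iff a\le b$.

### Previous results

Malliaris and Shelah [MS] proved that graphs omitting a half graph (*stable* graphs) have partitions of polynomial size in which every pair of parts is $\epsilon$-homogeneous. The optimal exponent was found in [CJ]. Malliaris and Pillay [MP] proved a version for arbitrary Keisler measures.

For hypergraphs, Chernikov and Starchenko [CS] and Ackerman, Freer and Patel [AFP] showed that it suffices for $E$ to be stable as a binary relation under every splitting of its variables. Terry and Wolf [TW] showed that this is not necessary. They asked which hereditary properties of 3-uniform hypergraphs admit *zero error*, that is, regular partitions with no irregular triples. They also showed that the analogous question for strong hypergraph regularity reduces to one about vertex partitions. They proved that being close to having stable 2-slices is necessary, and conjectured that it is sufficient.

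Chernikov and Towsner [CT1] refuted this conjecture and gave a new, asymmetric sufficient condition for $k=3$. They noted that "a precise combinatorial characterization, if there is one, remains open".

### New results

**Definition.** An *alternating tree of height $n$* in $E$ is a family of elements $a^i_\eta\in X_i$, for $i\in[k]$ and $\eta\in[k]^n$, such that
$$E(a^1_{\eta_1},\dots,a^k_{\eta_k})=(n-|\tau|)\bmod 2$$
whenever $\tau\in[k]^{<n}$ and $\eta_i$ extends $\tau i$ for every $i$.

We call $a^i_\eta$ the *entry* of *role* $i$ at the leaf $\eta$, and $(n-|\tau|)\bmod 2$ the *value* of the node $\tau$. Nothing is required of other tuples. The tree is *injective* if all its entries are distinct. From now on, "tree" means alternating tree.

**Theorem 1.** For a hereditary property $\mathcal H$ of $k$-uniform hypergraphs, the following are equivalent.

(a) For some $n$, no member of $\mathcal H$ contains an injective tree of height $n$.

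(b) For all $\epsilon>0$ and $t_0$ there is $T$ such that every sufficiently large member has an equipartition into $t\in[t_0,T]$ parts in which every $k$-tuple of parts is $\epsilon$-homogeneous.

(c) The same holds with the weaker conclusion that every $k$-tuple of distinct parts is $\epsilon$-regular.

For $k=3$, condition (c) is zero error for vertex partitions. The next theorem treats the partite setting of [CT1], where sides may be small.

**Theorem 2.** For a class $\mathcal H$ of finite $k$-ary relations closed under restriction to sub-boxes, the following are equivalent.

(a) For some $n$, no member contains a tree of height $n$.

(b) For all $M\ge 2$ and $f:\mathbb N\to(0,1]$ there is $K^*$ with the following property. For each member there are $K\in[M,K^*]$, sets $Z_i$ with $|Z_i|\le|X_i|/M$, and partitions of the sets $X_i\setminus Z_i$ into at most $K$ parts, such that every box of parts is $f(K)$-homogeneous.

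(c) For every $\epsilon>0$, the sides of each member have equipartitions of bounded size in which every box of parts is $\epsilon$-homogeneous.

(d) For every $\epsilon>0$, the sides of each member have partitions of bounded size in which every box of parts is $\epsilon$-regular.

If (a) fails, then for some $\epsilon=\epsilon(k)>0$ there are arbitrarily large members for which the partitions in (d) need $\Omega_k(\sum_i|X_i|)$ parts.

Put $\mathrm{Ack}_0(x)=x+1$ and $\mathrm{Ack}_{s+1}(x)=\mathrm{Ack}_s^{(x)}(x)$, where the superscript denotes iteration. Thus $\mathrm{Ack}_2(x)=x2^x$, and $\mathrm{Ack}_3$ has tower growth. Let $N_{k,n}(\epsilon)$ be the optimal bound on the number of parts per side in (d), for the class of all finite $k$-ary relations with no tree of height $n$.

**Theorem 3.** For $k\ge3$, $n\ge30$ and all sufficiently small $\epsilon$,
$$\mathrm{Ack}_{\lfloor n/6\rfloor-3}(\lceil1/\epsilon\rceil)\le N_{k,n}(\epsilon)\le \mathrm{Ack}_{n+3}(\lceil1/\epsilon\rceil).$$
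The same bounds hold for (c).

These relations have 2-slices of bounded VC-dimension. So $2^{\mathrm{poly}(1/\epsilon)}$ parts suffice if an $\epsilon$-fraction of the boxes may be exceptional [GSW]. The Ackermann growth comes entirely from removing those exceptions.

**Theorem 4.** Let $E$ be a relation on arbitrary sets with no tree of height $n$. Let $\mu_i$ be a finitely additive probability measure on all subsets of $X_i$. Let $\Delta_i$ be the Boolean algebra generated by the 1-slices of $E$ in coordinate $i$. For every $\epsilon>0$ there are finite partitions of the $X_i$ into members of $\Delta_i$ of positive measure such that every box of parts is $\epsilon$-homogeneous. Here densities are iterated integrals, and they do not depend on the order of integration.

Every Keisler measure extends to all subsets, so the case $k=2$ recovers [MP, Theorem 1.1] by Markov's inequality.

Section 6 answers a further question of [CT1]. All results concern vertex partitions; we do not address the "binary error" problem of [TW, CT2].

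The rank induction in Section 2 is inspired by [MP], and its counting step uses the substitution idea of [APS]. Alternating trees are partially specified analogues of the recursive blow-ups used in [CM] for a Ramsey problem. The forcing of successive refinements in Section 5 is in the spirit of [Go].

### Three elementary facts

**(F1)** An $\epsilon$-regular box $Q$ cannot contain two sub-boxes, both larger than $4\epsilon|Q|$, with densities at least $3/4$ and at most $1/4$. This is immediate from the definition.

**(F2)** For $k=2$, a half graph of size $2^n$ contains a tree of height $n$. Order the leaves by putting the first child first at nodes of value 1, and last at nodes of value 0.

Conversely, high trees contain long half graphs. At a node of value 1, take $x_j$ of role 1 below the first child and move to the second child. There, take $y_j$ of role 2 below the second child and move to the first. Repeat.

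**(F3)** A tree $(b^i_\eta)$ in a slice with free coordinates $I$ gives a tree of the same height in $E$. Choose a retraction $\phi:[k]\to I$ and put $a^i_\eta=b^i_{\phi(\eta)}$ for $i\in I$. Use the fixed arguments for the other roles.

## 2. Excluding a tree gives regularity

Give the finite sets $X_i$ probability measures $\mu_i$, with product $\mu$. Let $\pi_n(Q)$ be the probability that independent entries $a^i_\eta\sim\mu_i$ form a tree of height $n$ with all $a^i_\eta\in Q_i$. Thus $\pi_0(Q)=\mu(Q)$. Write $Q[i\to A]$ for $Q$ with its $i$th side replaced by $A$.

Let $\mathcal F_s$ be the class of functions bounded, for arguments at least 2, by a fixed iterate of $\mathrm{Ack}_s$.

**Proposition 5.** Let $g:\mathbb N\to\mathbb N$ be nondecreasing with $g(x)\ge x$. For each $n$ there is a nondecreasing function $\Phi_n(x)\geq x$, depending only on $k,n,g$, with the following property.

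Let $\mathcal Q$ be a family of at most $M$ boxes, each with $\pi_n(Q)\le1/\Phi_n(M)$. Then there are $N\in[M,\Phi_n(M)]$ and sets $Z_i$ with $\mu_i(Z_i)\le1/M$ such that, for each $Q\in\mathcal Q$, the set $\prod(Q_i\setminus Z_i)$ is covered by at most $N^n$ boxes. In each covering box, one of the values $0,1$ is taken only on a set of $\mu$-measure at most $1/g(N)$.

If $g\in\mathcal F_2$, then $\Phi_n\in\mathcal F_{n+2}$.

*Proof.* For $n=0$, take $\Phi_0=g$ and $N=M$, and cover each $Q$ by itself.

For $n\ge1$, put $G(x)=4g(\Phi_{n-1}(2kx^2))$. Given $Q$ and $i$, call $A\subseteq Q_i$ *$K$-small* if $\pi_{n-1}(Q[i\to A])\le1/K$. Let $\varphi_{Q,i}(J,K)$ be the supremum of the measures of unions of at most $J$ such sets.

*Choosing scales.* Put $\beta=1/(4M^2)$. Colour each pair $J<K$ from the sequence $M,G(M),G^{(2)}(M),\dots$ by recording all the numbers $\varphi_{Q,i}(J,K)$ to within $\beta$. This uses at most $C=(4M^2)^{kM}$ colours. Set $\rho=C^{(2k+1)C}$ and $\Phi_n(M)=G^{(\rho)}(M)$. By Ramsey's theorem, the first $\rho$ terms contain a monochromatic set $K_0<\dots<K_{2k}$. Put $K_{2k+1}=\Phi_n(M)$. Then $K_{a+1}\ge G(K_a)$ for all $a$.

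*Decomposing the sides.* For each $Q$ and $i$, select at most $K_0$ sets that are $K_{2i}$-small and whose union has measure at least $\varphi_{Q,i}(K_0,K_{2i})-\beta$. From the rest of $Q_i$, repeatedly discard $K_{2i}$-small sets of measure at least $2/K_{2i-1}$ until none remains. Call the remainder $R_i$.

At most $K_0+K_{2i-1}/2\le K_{2i-1}$ sets were selected or discarded. So the discarded measure is at most
$$\varphi_{Q,i}(K_{2i-1},K_{2i})-\varphi_{Q,i}(K_0,K_{2i})+\beta\le2\beta .$$

*The remainder is nearly constant.* We claim that in $R=\prod R_i$, the value $b=n\bmod2$ is taken on a set of measure less than $4/K_1$.

Take independent random families $T_1,\dots,T_i$, each indexed as a tree of height $n-1$, and random points $x_{i+1},\dots,x_k$. Let $p_i$ be the probability of the following event:

- each $T_j$ is a tree in $Q[j\to R_j]$, and each $x_j\in R_j$;
- $E(y_1,\dots,y_i,x_{i+1},\dots,x_k)=b$ whenever each $y_j$ is an entry of role $j$ in $T_j$.

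If the claim fails, then $p_0\ge4/K_1$. Suppose $p_{i-1}\ge4/K_{2i-1}$. Fix all variables of the $(i-1)$st event except $x_i$, and let $A\subseteq R_i$ be the set of $x_i$ satisfying that event. With probability at least $2/K_{2i-1}$ we have $\mu_i(A)\ge2/K_{2i-1}$, and then $A$ is not $K_{2i}$-small. Any tree $T_i$ in $Q[i\to A]$ satisfies the $i$th event. Hence
$$p_i\ge\frac{2}{K_{2i-1}K_{2i}}\ge\frac4{K_{2i+1}}.$$
In the $k$th event, $T_1,\dots,T_k$ join to form a tree of height $n$ in $Q$. So $\pi_n(Q)\ge4/\Phi_n(M)$, a contradiction.

*Induction.* Put $M'=2kMK_0\le2kK_0^2$. There are at most $M'$ boxes $Q[i\to A]$ with $A$ selected, and each has $\pi_{n-1}\le1/\Phi_{n-1}(M')$. Apply the induction hypothesis to all of them at once. It gives $N\in[M',\Phi_{n-1}(M')]$ and exceptional sets of measure at most $1/M'$. Adding the discarded sets gives measure at most $1/M'+2M\beta\le1/M$.

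Outside the exceptional sets, $Q$ is covered by $R$ and at most $kK_0N^{n-1}$ further boxes, so by at most $N^n$ boxes. The box $R$ qualifies because $4/K_1\le1/g(N)$.

Finally, if $g\in\mathcal F_2$ then inductively $G\le \mathrm{Ack}_{n+1}^{(c)}$ for a constant $c$. So $\Phi_n(M)\le\mathrm{Ack}_{n+2}(c\rho)$, which lies in $\mathcal F_{n+2}$. ∎

**Corollary 6.** Given $n\ge1$, $M$ and $f$, there is $K^*=K^*(M)$ such that the conclusion of Theorem 2(b), taken with respect to the $\mu_i$, holds whenever $\pi_n(\prod X_i)$ is sufficiently small. If the spaces $(X_i,\mu_i)$ coincide, then the partitions can be taken to coincide. If $1/f$ is polynomial, then $K^*\in\mathcal F_{n+2}$.

*Proof.* Write $K=2^{kN^n}$, and choose $g$ with $g(N)\ge(NK)^k/f(K)$ for all $N$. Apply Proposition 5 to the full box, with $(k+1)M$ in place of $M$. If the spaces coincide, replace each $Z_i$ by $\bigcup_j Z_j$ and use the sides from all coordinates in the next step.

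The sides of the covering boxes cut $X_i\setminus Z_i$ into at most $K$ atoms. Move the atoms of measure less than $1/(NK)$ into $Z_i$, which then has measure at most $1/M$. Each box of remaining atoms lies in a covering box and has measure at least $(NK)^{-k}$. It is therefore $f(K)$-homogeneous. ∎

**Proof of (a)⇒(b)⇒(c)⇒(d) in Theorem 2.** Corollary 6 gives (a)⇒(b), and (c)⇒(d) is trivial.

Assume (b), with $f(K)=K^{-1}(2K^2)^{-k}$. Let $M_0$ be a large constant multiple of $\lceil 1/\epsilon\rceil$, and put $M_{j+1}=K^*(M_j)^3$. For a given member there is $j\le k$ such that no side has size in $[M_j,M_{j+1})$. Apply (b) with $M=M_j$.

If $|X_i|<M$, then $Z_i$ is empty, and we partition $X_i$ into singletons. Otherwise $|X_i|\ge K^3$. In that case cut each part into pieces of size $\lfloor|X_i|/K^2\rfloor\ge M$, leaving at most $|X_i|/M$ vertices over.

All singletons and pieces have measure at least $1/(2K^2)$, so all their boxes are $1/M$-homogeneous. Distribute the leftover and exceptional vertices evenly among the pieces. Each piece grows by a factor $1+O(1/M)$. We obtain equipartitions into at most $2K^2$ parts in which every box is $O_k(1/M)$-homogeneous. ∎

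The bound obtained is a function in $\mathcal F_{n+2}$ of $\lceil1/\epsilon\rceil$. This proves the upper bound in Theorem 3.

**Proof of (a)⇒(b)⇒(c) in Theorem 1.** If there is no injective tree of height $n$, then $\pi_n(V^k)\le k^{2n+2}/|V|$. For large $|V|$, apply Corollary 6 with a common partition and cut it as above. There are at least $K^2/2$ pieces, which exceeds $t_0$ when $M$ is large. The implication (b)⇒(c) is trivial. ∎

**Proof of Theorem 4.** We use two known facts.

1. An average $h(u,v)$ of binary relations omitting a fixed half graph is stable [BK, Theorem 5.14]. In particular, $\lim_a\lim_b h(u_a,v_b)=\lim_b\lim_a h(u_a,v_b)$ whenever both limits exist. This includes finitely additive averages, since on finitely many rows and columns these are finite convex combinations.
2. For a bounded function with this double-limit property, the two iterated integrals against any finitely additive probability measures agree [Gr, Si].

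By (F2) and (F3), the 2-slices of $E$ omit a fixed half graph. Stability is preserved by Boolean combinations. Hence any fixed Boolean combination of instances of $E$ and unary predicates is uniformly stable in each pair of its variables. By the two facts, adjacent integrations can be interchanged, so Fubini's theorem holds for such combinations.

Beyond finite additivity, this is all that Proposition 5 and Corollary 6 use. Their proofs remain valid when small sets are required to lie in $\Delta_i$, because the sets $A$ in the claim then lie in $\Delta_i$.

It remains to absorb $Z_i$. Let $\alpha_i$ be the infimum, over finite $\Delta_i$-partitions of $X_i$, of the largest measure of a part. Take $\epsilon'\ll\epsilon$ and $f\equiv\epsilon'$. Choose $M$ with $1/M\le\epsilon'$, and with $1/M\le\epsilon'\alpha_i$ whenever $\alpha_i>0$.

If $\alpha_i>0$, add $Z_i$ to a part of measure at least $\alpha_i$. Otherwise cut $Z_i$ into sufficiently small members of $\Delta_i$ and share them nearly proportionally among the parts. In either case each part grows by a factor $1+O(\epsilon')$. ∎

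## 3. A normal form for trees

For the converse implications we need some control of the tuples that a tree leaves unspecified. Assume that (a) fails in Theorem 1 or Theorem 2. We define a class $\mathcal C$ containing trees of every height.

In the *partite case* (Theorem 2), let $\mathcal C=\mathcal H$.

In the *hypergraph case* (Theorem 1), consider symmetric relations on finite sets $U$, with arbitrary values on tuples with repetitions. A *blow-up* replaces each element of $U$ by any finite number of copies. A $k$-set of copies is an edge if the underlying tuple has value 1. Let $\mathcal C$ consist of the symmetric relations all of whose blow-ups lie in $\mathcal H$.

To see that this $\mathcal C$ contains a tree of height $n$, take an injective tree of height $n+2h$ in a member of $\mathcal H$. For $(i,\eta)\in U=[k]\times[k]^n$, consider the set of entries of role $i$ below $\eta$. If $h$ is large, Ramsey's theorem shrinks these disjoint sets to any prescribed size $q$ so that whether a $k$-set is an edge depends only on its intersection sizes with them. This defines a symmetric relation on $U$ containing a tree of height $n$. One such relation occurs for infinitely many $q$, and it lies in $\mathcal C$.

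In either case, **let $r$ be least such that the $r$-slices of members of $\mathcal C$ contain trees of every height.** A unary relation has no tree of height 2, so $r\ge2$. We may assume that the free coordinates are $1,\dots,r$. We call the fixed arguments $c_{r+1},\dots,c_k$ *parameters*. Trees in these slices are $r$-branching.

A *subtree* of a tree $T$ is a tree whose leaves are distinct leaves of $T$, carrying the same entries.

**Lemma 7.** Let $F$ be an $s$-ary relation on the leaves of a tree $T$, and suppose that $F$ has no tree of height $d$. If $T$ is high enough in terms of its branching and $s,d,n$, then $T$ has a subtree of height $n$ on which $F$ is constant on tuples of distinct leaves.

*Proof.* We may assume that $n$ and the height of $T$ are even.

First, any $q$-colouring of the leaves of a tree of height $qn$ has a monochromatic subtree of height $n$. Indeed, either some bottom subtree of height $n$ has only the last colour, or we choose a leaf of another colour from each bottom subtree and induct on $q$.

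The usual product argument follows. Given a colouring of the product of the leaf sets of several sufficiently high trees, there are high subtrees with monochromatic product. To find them, make each tree much higher than the preceding ones, colour each leaf of the last tree by the colouring it induces on the others, and induct.

Now induct on $d$, the case $d=0$ being vacuous. For each node $\theta$ at depth $n$, take the subtree $T_\theta$ below it. Shrink these, keeping them high, so that $F$ is constant on $T_{\theta_1}\times\dots\times T_{\theta_s}$ for all distinct $\theta_1,\dots,\theta_s$.

If the restriction of $F$ to some $T_\theta$ has no tree of height $d-1$, apply induction there. Otherwise none of the constants equals $d\bmod2$, since we could then join $s$ such $F$-trees into one of height $d$. So all the constants agree. Choose one leaf from each $T_\theta$. ∎

Regard entries formally, as pairs (role, leaf). An $r$-tuple is *admissible* if its entries are distinct and:

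- in the partite case, its $i$th member is an entry of role $i$;
- in the hypergraph case, each member is an entry of any role or a parameter.

A tree in an $r$-slice is *normal* if the following holds for every node $\sigma$. Whenever fewer than $r$ members of an admissible tuple lie below $\sigma$, replacing those members by distinct entries below $\sigma$ of the same roles does not change the value of the slice.

**Lemma 8.** The $r$-slices contain normal trees of every height in which each map $\eta\mapsto a^i_\eta$ is injective.

*Proof.* Call a tree *weakly normal* if the condition holds when restricted to tuples whose entries lie at distinct leaves. We show by induction on $n$ that every sufficiently high tree has a weakly normal subtree of height $n$. The case $n=0$ is trivial.

Fixing at least one argument of the $r$-slice and prescribing roles for the remaining arguments gives a relation on leaves. By minimality of $r$, Lemma 7 applies to all such relations with one value of $d$. Apply it first to those obtained by fixing arguments to be parameters. This will give the condition at the root.

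Take a node of value $n\bmod2$. Below its children choose subtrees $T_1,\dots,T_r$, each much higher than the preceding ones. For $c=r,r-1,\dots,1$, proceed as follows. Let $C_c$ consist of the parameters, the entries of $T_1,\dots,T_{c-1}$, and the entries at the leaves marked so far. Its size is bounded in terms of $k$ and the heights of $T_1,\dots,T_{c-1}$. Use Lemma 7 to find a high subtree $T_c'$ of $T_c$ on which all relations obtained by fixing arguments in $C_c$ are constant on distinct leaves. Then mark $r$ leaves of $T'_c$.

Consider an admissible tuple from these subtrees and the parameters, with entries at distinct leaves, that does not lie wholly in one $T'_c$. For $c=r,\dots,1$ in turn, move its entries in $T'_c$ to marked leaves, sending position $j$ to the $j$th marked leaf and keeping roles. No step changes the value. So the value depends only on the parameters used, the roles, and the subtree containing each entry.

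Replace each $T'_c$ by a weakly normal subtree of height $n-1$, and join them. At a node other than the root, the condition holds by induction for tuples lying within one $T'_c$, and by the preceding paragraph for all other tuples.

Finally, from a weakly normal tree $(b^i_\eta)$ of height $n+2$, define $a^i_\eta=b^i_{\eta ii}$. Distinct entries now come from distinct old leaves, so the new tree is normal. The old nodes $\eta$ and $\eta i$ give two choices of the other arguments, all below $\eta$, for which $a^i_\eta$ yields opposite values. For $\eta'\ne\eta$, weak normality shows that $a^i_{\eta'}$ yields equal values. Hence $a^i_\eta\neq a^i_{\eta'}$. ∎

## 4. Trees force irregularity

We prove (d)⇒(a) in Theorem 2 and (c)⇒(a) in Theorem 1. We treat the two cases together, except that the hypergraph case with $r=2$ is postponed to §4.5. Implied constants depend only on $k$.

### 4.1 The example

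Let $m=2r(r-1)+1$ and $\Sigma=\{0,\dots,m-1\}$. We embed $\Sigma^L$ into the leaves below a sufficiently high node of a tree from Lemma 8, by recursion on $L$. For $L=0$ choose any leaf.

For $L\ge1$, send $0^L$ to a leaf below the second child. From the first child, run a downward path through $L$ *blocks*, numbered $L-1,\dots,0$ **from top to bottom**. Each block has $2r$ nodes, at which the path takes the directions $1,1,2,2,\dots,r,r$. Label the $m-1$ children leaving the path in each block by the nonzero letters. Embed the words $0^j\ell v$, recursively in $v$, below the child labelled $\ell$ in block $j$. The number of words attached to a block thus increases geometrically down the path.

In the partite case, let $X_i$, for $i\le r$, consist of the entries of role $i$ at these leaves. Let $X_j=\{c_j\}$ for $j>r$.

In the hypergraph case, take a blow-up. For $i\le r$, let $X_i$ contain $\Lambda+1$ copies of the role $i$ entry for each word beginning with 1, and $\Lambda$ copies for each other word. Here $\Lambda=\Lambda(k)$ is chosen in §4.4. For $j>r$, let $X_j$ consist of $|X_1|$ copies of $c_j$.

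In both cases we obtain a member of $\mathcal H$ on $V=\bigsqcup X_i$. Write $[w]\subseteq\Sigma^L$ for the *cylinder* of extensions of a word $w$. For $S\subseteq\Sigma^L$ and $i\le r$, let $X_i(S)$ be the set of vertices of $X_i$ over $S$, and let $V(S)=\bigcup_{i\le r}X_i(S)$. We abbreviate $X_i([w])$ and $V([w])$ to $X_i[w]$ and $V[w]$.

Call a word *principal* if it is empty or ends in a nonzero letter. Every word is uniquely of the form $w=u0^j$ with $u$ principal. Put $D(w)=[u]\setminus[w]$. For $|w|<L$, the set $D(w)$ consists of the words embedded below block $j$ of the path belonging to $u$. The set $D(w0)$ consists of the words embedded below the top node of that block.

For $i\le r$ and $b\in\{0,1\}$, this block has a node of value $b$ at which the path takes direction $i$. Its other children, with labels $\ell_h$, give a *test*
$$Y(w,i,b)=\prod_{h\le r,\ h\ne i}X_h[w\ell_h]\times\prod_{h>r}X_h .$$
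A vertex $x$ *answers* $c$ to this test if $E(x,y)=c$, with $x$ in position $i$, for all $y\in Y(w,i,b)$. In the partite case we consider only $x\in X_i$. In the hypergraph case we ignore tuples $y$ containing $x$ or a copy of the same entry as $x$. The tests have three properties.

- **(T1)** Every $x\in X_i(D(w))$ answers $b$ to $Y(w,i,b)$.
- **(T2)** Every $x\notin V(D(w0))$ answers both $Y(w,i,0)$ and $Y(w,i,1)$, and gives the same answer to both.
- **(T3)** If $r\ge3$, every vertex answers each test. Its answer is constant on each set $X_h(D(w))$ and each set $X_h[w\ell]$ with $\ell\ne0$.

Property (T1) is the definition of a tree. Property (T2) is normality at the top node of the block. For (T3), apply normality to the children leaving the path in the block, and to the node on the path just below the block. Each has at most $2<r$ of the arguments below it.

### 4.2 Each part is concentrated on a few cylinders

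Choose $\kappa>0$ small in terms of $k$ and $\Lambda$. Set $\gamma=r\kappa$ and $\epsilon=\kappa^k/5$. Suppose that $V$ has a partition as in Theorem 2(d) or Theorem 1(c) for this $\epsilon$. In the hypergraph case, take $t_0$ large and then $L$ large in terms of $T$.

For a part $P$, write $\mu_P(Y)=|P\cap Y|/|P|$. Call $Y$ *heavy* if $\mu_P(Y)\ge\kappa$ for at least one part in the partite case, or for at least $k$ parts in the hypergraph case. Call a word $w$ with $|w|<L$ *available* if $X_i[w\ell]$ is heavy for all $i\le r$ and $\ell\in\Sigma$. By averaging, the sets $X_j$ with $j>r$ are heavy and the empty word is available.

Let $w$ be available and let $P$ be a part. Then:

**(S)** For each test at $w$, the vertices answering 0 and the vertices answering 1 cannot both have $\mu_P$-measure at least $\kappa$.

Otherwise, choose distinct parts other than $P$ witnessing that the sides of the test are heavy. Together with $P$, they form a box with two sub-boxes of relative size at least $\kappa^k$ on which $E$ is respectively 0 and 1. The ignored tuples form a negligible fraction of these sub-boxes when $L$ is large. This contradicts (F1).

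It follows that, for available $w$,
$$\mu_P(V(D(w)))>\gamma\quad\Longrightarrow\quad\mu_P\big(V\setminus V(D(w0))\big)\le\gamma. \tag{1}$$
Indeed, some $X_i(D(w))$ has measure greater than $\kappa$. By (T1) and (S), the vertices answering $1-b$ to $Y(w,i,b)$ have measure less than $\kappa$, for each $b$. By (T2), these two sets cover $V\setminus V(D(w0))$.

**Lemma 9.** Let $\mathcal S$ be a set of words whose cylinders partition $\Sigma^L$. Suppose that all members of $\mathcal S$ and all their prefixes are available. Then for each part $P$, at most $2m$ of the sets $V[s]$, $s\in\mathcal S$, cover $V(\Sigma^L)$ up to $\mu_P$-measure $2m\gamma$.

*Proof.* Write $p(S)=\mu_P(V(S))$. If a principal word $u$ is a prefix of a member of $\mathcal S$, let $\bar u$ be the unique member of $\mathcal S$ of the form $u0^j$. Call such a word $u$ *captured* if $p(D(\bar u))>\gamma$. If $u$ is not captured, then $[\bar u]$ covers $[u]$ up to mass $\gamma$. So we are done if the empty word is not captured.

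Otherwise take a longest captured word $u$, and the least $j$ with $p(D(u0^j))>\gamma$. Then $j\ge1$ and $u0^j$ is available. By (1), all but $2\gamma$ of the mass lies in $D(u0^{j+1})\setminus D(u0^{j-1})$. This set is a union of $2(m-1)$ cylinders $[u']$, with $u'$ principal and longer than $u$.

Each such $u'$ either extends a member of $\mathcal S$, or is a prefix of a member and is not captured. In both cases one cylinder from $\mathcal S$ covers $[u']$ up to mass $\gamma$. ∎

We use the lemma in the following form. Take disjoint subsets $Y_\alpha$ of $V(\Sigma^L)$ such that each $V[s]$, $s\in\mathcal S$, meets at most one of them. Call a vertex of $Y_\alpha$ *stray* if its part $P$ has $\mu_P(Y_\alpha)<\kappa$. By Lemma 9, stray vertices form at most a $2m\gamma+2m\kappa$ fraction of any part. Hence
$$\text{the number of stray vertices is }O(\kappa|V|). \tag{2}$$

### 4.3 Tests remain available at deep levels

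In the partite case put $\lambda=L-2$. In the hypergraph case put $z=|V|/t$, and let $\lambda$ be largest with $\Lambda m^{L-\lambda-2}\ge4kz$. Then $m^\lambda=\Theta(t)$, and $3\le\lambda\le L-2$ by the choice of $t_0$ and $L$.

Call a word of length at most $\lambda$ *good* if all its one-letter extensions are available. Let $\mathcal S$ consist of the minimal words that are not good or have length $\lambda$. Then Lemma 9 applies to $\mathcal S$. Let $\mathcal B$ be the set of members of $\mathcal S$ that are not good.

For each $w\in\mathcal B$, choose a set $Y_w=X_i[w\ell\ell']$ that is not heavy. In the partite case all its vertices are stray. In the hypergraph case at least half are stray, since $|Y_w|\ge4kz$ and parts have size at most $2z$. Also $|Y_w|=\Omega(m^{-|w|}|V|)$. Therefore (2) gives
$$\sum_{w\in\mathcal B}m^{-|w|}=O(\kappa). \tag{3}$$
Thus all but an $O(\kappa)$ fraction of the words of length $\lambda$ lie in $\mathcal S\setminus\mathcal B$.

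In the partite case, at least half of the sets $X_1[w]$ with $|w|=L-2$ are therefore heavy. One part witnesses this for at most $1/\kappa$ of them. So there are at least $\kappa m^{L-2}/2=\Omega(|V|)$ parts. **This completes the proof of Theorem 2.**

### 4.4 The hypergraph case with $r\ge3$

Here we show that the parts cannot have equal sizes.

Let $\mathcal W$ be the set of words $w=u0\in\mathcal S\setminus\mathcal B$ with $u$ principal. By (3), $\mathcal W$ contains $\Omega(t)$ words beginning with 1, and $\Omega(t)$ words beginning with 2. For $w\in\mathcal W$, let $U_w$ be the set of vertices that answer $b$ to $Y(w,1,b)$ for both $b$.

By (T1)–(T3), $U_w\subseteq V[u]$, and $U_w$ is a union of $q_w$ sets $X_i[v]$ with $|v|=\lambda+1$, where $1\le q_w\le rm^2$. In particular, $|U_w|=\Theta(z)$. By (S) and (T3), every part satisfies
$$\mu_P(U_w)<\kappa\quad\text{or}\quad\mu_P(U_w)\ge1-2\kappa .$$

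The words $u$ are distinct, have equal length, and are proper prefixes of members of $\mathcal S$. So each cylinder from $\mathcal S$ meets at most one $[u]$, and (2) applies to the sets $U_w$. We can therefore choose $w,w'\in\mathcal W$, beginning with 1 and 2 respectively, such that $U_w$ and $U_{w'}$ have only $O(\kappa z)$ stray vertices. As all parts have size $z\pm1$,
$$|U_w|/z=p+O(\kappa),\qquad |U_{w'}|/z=p'+O(\kappa)$$
for positive integers $p,p'=O(1)$.

On the other hand, $|U_w|/|U_{w'}|=q_w(\Lambda+1)/(q_{w'}\Lambda)$. So $1+1/\Lambda$ is within $O(\kappa)$ of the fraction $pq_{w'}/(p'q_w)$. The denominator is at most a constant $C=C(k)$, independent of $\Lambda$ and $\kappa$. Such a fraction is at most 1 or at least $1+1/C$. Taking $\Lambda=2C$ and then $\kappa$ small gives a contradiction.

### 4.5 The hypergraph case with $r=2$

By (F2), for every $M$ the property $\mathcal H$ contains a hypergraph with classes $X_1=\{x_1,\dots,x_M\}$, $X_2=\{y_1,\dots,y_M\}$ and $X_3,\dots,X_k$, all of size $M$, in which a transversal through $x_a,y_b$ is an edge exactly when $a\le b$. Take $\kappa$ small, $\epsilon=\kappa^k/5$, $t_0$ large and $M$ large in terms of $T$. Suppose that a partition as in (c) exists.

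Call a vertex of $X_i$, for $i\le2$, *central* if its part $P$ contains at least $\kappa|P|$ vertices of $X_i$ on each side of it. At most $4(\kappa|V|+t)<M/2$ vertices are not central. So for more than $M/2$ indices $a$, both $x_a$ and $y_a$ are central.

Suppose that for one such index, $x_a\in P$ and $y_a\in P'$ with $P\neq P'$. The $x$'s of $P$ before $a$ and the $y$'s of $P'$ after $a$ give value 1. The opposite choices give value 0.

If there is no such index, then there are two indices $a<a'$ with central vertices $x_a,y_a\in P$ and $x_{a'},y_{a'}\in P'\ne P$, since parts have size less than $M/2$. The $x$'s of $P$ before $a$ and the $y$'s of $P'$ after $a'$ give value 1. The $y$'s of $P$ before $a$ and the $x$'s of $P'$ after $a'$ give value 0.

In either case, add distinct parts witnessing that $X_3,\dots,X_k$ are heavy. The resulting box contradicts (F1). **This completes the proof of Theorem 1.** ∎

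## 5. The Ackermann lower bound

It suffices to treat $k=3$, since adding singleton sides does not increase the height of trees. All words in this section are over $\mathbb F_3$, and $x|t$ denotes the prefix of $x$ of length $t$.

For a prefix-free set $\mathcal D$ of words of length at most $L$, define a relation on three copies of $\mathbb F_3^L$ by
$$E_{\mathcal D}(x,y,z)=1\iff (x,y,z)\in[u]\times[u+d]\times[u-d]\ \text{ for some }d\in\mathcal D,\ u\in\mathbb F_3^{|d|}.$$
This relation is invariant under cyclic shifts of the coordinates. Since $d$ must be the unique prefix of $z-y$ lying in $\mathcal D$, we have, for $d\in\mathcal D$,
$$(y,z)\in[u+d]\times[u-d]\quad\Longrightarrow\quad\big(E_{\mathcal D}(x,y,z)=1\iff x\in[u]\big). \tag{4}$$

### 5.1 The construction

For $a$ large in terms of $s$, we define a prefix-free set $\mathcal D_s(a)$ whose set of word lengths is an interval $[a,F_s(a))$. Start with $\mathcal D_0(a)=\mathbb F_3^a$ and $F_0(a)=a+1$.

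For the recursive step, put $h=\lfloor a/4\rfloor$ and $q=3^h$, and identify $\mathbb F_3^{2h}$ additively with $\mathbb F_q^2$. Take $2a$ disjoint parabolas
$$\Gamma_j=\{(v,v^2+c_j):v\in\mathbb F_q\},\qquad 0\le j<2a.$$
Put $b_0=a-2h\ge a/2$ and $b_{j+1}=F_s(b_j)$. Using concatenation of words, define
$$\mathcal D_{s+1}(a)=\bigcup_{j<2a}\Gamma_j\,\mathcal D_s(b_j),\qquad F_{s+1}(a)=2h+b_{2a}.$$
Since $b_a\ge a$, induction on $s$ gives $F_s(a)\ge\mathrm{Ack}_s(a)$.

**Lemma 10.** Every tree in $E_{\mathcal D_s(a)}$ has height at most $6s+7$.

*Proof.* Call the cylinders of length $2h$ *cells*; if $s=0$, use length $a$ instead. The relation vanishes on $[u]\times[v]\times[w]$ unless $u+v+w=0$. So in a nonempty box on which the relation is identically 1, each side lies in a single cell.

In a tree, pass three nodes of value 1, in directions 1, 2 and 3 respectively. This takes at most six steps, and the remaining subtree lies in one product of cells. There the relation is either constant, so that its trees have height at most 1, or a copy of some $E_{\mathcal D_{s-1}(b_j)}$. Induction finishes the proof. ∎

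For a function $f$ on $\mathbb F_3^L$, write $f[u]$ for its mean on $[u]$.

**Lemma 11.** Fix $s$ and $\theta>0$. There is a function $\phi_{s,\theta}(a)$, tending to zero faster than every power of $1/a$, with the following property. Let $L\ge F_s(a)$ and $f,g:\mathbb F_3^L\to[0,1]$. For all $x$ outside a set of density at most $\phi_{s,\theta}(a)$, and for every $t\in[a,F_s(a))$, some $d\in\mathcal D_s(a)$ of length $t$ satisfies
$$f[(x|t)+d]+g[(x|t)-d]\le\mathbb Ef+\mathbb Eg+\theta .$$

*Proof.* For $s=0$, average over $d$; there are no exceptions.

For the step from $s$ to $s+1$, the quadratic Gauss sum estimate shows that every nontrivial character has mean at most $q^{-1/2}$ in absolute value on $\Gamma_j$. By Parseval's identity,
$$\mathbb E_{u\in\mathbb F_q^2}\big|\mathbb E_{d\in\Gamma_j}f[u+d]-\mathbb Ef\big|^2\le1/q,$$
and likewise for $g[u-d]$. By Chebyshev's inequality, for all but a $32/(q\theta^2)$ fraction of the words $u$, there is $d\in\Gamma_j$ with
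$$f[u+d]+g[u-d]\le\mathbb Ef+\mathbb Eg+\theta/2.$$

For each such $u$, apply the induction hypothesis with $b_j$ and $\theta/2$ to the restrictions of $f$ and $g$ to these two cylinders. This handles all $t\in[2h+b_j,2h+b_{j+1})$. The total exceptional density is at most
$$\sum_{j<2a}\Big(\frac{32}{q\theta^2}+\phi_{s,\theta/2}(b_j)\Big).$$
This has the required decay because every $b_j\ge a/2$. ∎

### 5.2 Regular partitions are nearly discrete

**Proposition 12.** Let $a$ be large in terms of $s$, let $L=F_s(a)$, and let $\epsilon\le3^{-4a}$. If partitions $\mathcal P_1,\mathcal P_2,\mathcal P_3$ of $\mathbb F_3^L$ make every box $\epsilon$-regular for $E_{\mathcal D_s(a)}$, then $|\mathcal P_1|\ge L$.

*Proof.* Put $\delta=1/100$ and $\kappa=3^{-a}\le\delta$. Let $A,B,C$ be parts of the three partitions, and let $d\in\mathcal D_s(a)$. By (4) and (F1),
$$\mu_A[u],\ \mu_B[u+d],\ \mu_C[u-d]\ge\kappa\quad\Longrightarrow\quad\mu_A[u]\ge1-\delta. \tag{5}$$
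The cyclic versions also hold.

Call a part *$t$-concentrated* if at least a $1-\delta$ fraction of it lies in one cylinder of length $t$. Let $Z_i^t$ be the set of $x$ whose part $A\in\mathcal P_i$ satisfies $\mu_A[x|t]<1-\delta$. These sets increase with $t$. We prove by induction that they have density at most $2\delta$ for $a\le t<L$.

Every part has mass at least $\kappa$ in some cylinder of length $a$. Every such cylinder has mass at least $\kappa$ in some part of each partition. By (5), every part is $a$-concentrated. This proves the case $t=a$.

Assume the bound at $T-1$, where $a<T<L$. Apply Lemma 11, with $\theta=1/4$, to the indicators of $Z_2^{T-1}$ and $Z_3^{T-1}$. As $a$ is large, the exceptional set $U$ has density at most $\delta/4$. So the parts $A\in\mathcal P_1$ with $\mu_A(U)\ge1/4$ have total density at most $\delta$.

Let $A$ be any other part, and suppose that it is $(t-1)$-concentrated, where $a<t\le T$. Some cylinder $[u]$ of length $t$ has $\mu_A[u]\ge(1-\delta)/3>1/4$. This cylinder contains a point outside $U$. Hence there is $d\in\mathcal D_s(a)$ of length $t$ such that the density of $Z_2^{T-1}$ in $[u+d]$ and the density of $Z_3^{T-1}$ in $[u-d]$ are both at most $4\delta+1/4<1/2$.

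Put $v=u+d$. Since $Z_2^{t-1}\subseteq Z_2^{T-1}$, at least half of $[v]$ is covered by parts of $\mathcal P_2$ that are concentrated in the parent cylinder of $[v]$. These parts have total size at most $3|[v]|/(1-\delta)\le4|[v]|$. So one of them, $B$, has $\mu_B[v]\ge1/8$. Similarly some $C\in\mathcal P_3$ has $\mu_C[u-d]\ge1/8$. By (5), $A$ is $t$-concentrated.

Starting from $a$-concentration, it follows that $A$ is $T$-concentrated. Thus $Z_1^T$ has density at most $2\delta$. Cyclic symmetry gives the same for $Z_2^T$ and $Z_3^T$, completing the induction.

Finally, outside $Z_1^{L-1}$, each part of $\mathcal P_1$ lies in a single cylinder of length $L-1$. Therefore $|\mathcal P_1|\ge(1-2\delta)3^{L-1}\ge L$. ∎

To finish the proof of Theorem 3, take $s=\lfloor n/6\rfloor-2\ge3$ and $a=\lfloor\frac14\log_3(1/\epsilon)\rfloor$. By Lemma 10 there is no tree of height $n$. For small $\epsilon$, Proposition 12 gives
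$$N_{k,n}(\epsilon)\ge\mathrm{Ack}_s(a)\ge\mathrm{Ack}_{s-1}(2^{2^a})\ge\mathrm{Ack}_{s-1}(\lceil1/\epsilon\rceil).\qquad∎$$

## 6. Strong stable regularity

Chernikov and Towsner [CT1] also ask whether stable regularity implies *strong* stable regularity, in which the error depends on the number of parts. Theorem 2 shows that it does when the exceptional set is measured against the whole side, as in [CT2]. The definition in [CT1] asks instead that $|Z_i|\le\epsilon|A_i|$ for some nonexceptional part $A_i$ of $X_i$. With that definition the answer is no.

Let each of three sides be $B\times\{0,1\}^L$, where $B=B_1\sqcup\dots\sqcup B_L$ and $|B_j|$ is proportional to $j^{-2}$. Each vertex has an *index* $j$ and a bit string $\xi$. Declare a triple to be an edge if exactly two of its vertices share an index $j$ and the third has $\xi_j=1$.

This relation is a Boolean combination of equalities of indices and permutations of the relation "$y,z$ share an index $j$, and $\xi_j(x)=1$". Each of these has bounded tree height. Indeed, after passing two nodes of value 1 in the directions of the two matched coordinates, both indices are fixed and the relation is at most unary. By Lemma 7, a Boolean combination of such relations also has bounded tree height, since a subtree of height 2 takes both values on distinct leaves. So the hereditary class generated by these examples satisfies Theorem 2(c).

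Now take partitions with at most $K$ nonexceptional parts per side, satisfying the stronger condition on the $Z_i$ for a small absolute constant $\epsilon$. Let $L$ be large in terms of $K$. Let $A$ be a largest nonexceptional part over all sides, of density $\alpha\ge1/(2K)$.

The string $\xi$ has entropy at least $L-\log_2(1/\alpha)$ on $A$. By subadditivity of entropy, only $O(\log(2/\alpha))$ bits have mean outside $[0.4,0.6]$ on $A$. At most ten indices occupy more than a tenth of $A$ each. So for some $j=O(\log(2/\alpha))$, each value of $\xi_j$ occurs, with index different from $j$, on at least $0.3|A|$ vertices of $A$.

Index $j$ has density at least $1/(2j^2)\ge2\epsilon\alpha$, while the exceptional sets have density at most $\epsilon\alpha$. So each of the other two sides has a nonexceptional part in which index $j$ has proportion at least $\epsilon\alpha$. The box formed by $A$ and these two parts is not $\epsilon^2/(20K^2)$-homogeneous. Strong stable regularity in the sense of [CT1] therefore fails.

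## References

- [AFP] N. Ackerman, C. Freer, R. Patel, *Stable regularity for relational structures*, arXiv:1712.09305.
- [APS] N. Alon, J. Pach, J. Solymosi, *Ramsey-type theorems with forbidden subgraphs*, Combinatorica 21 (2001).
- [BK] I. Ben Yaacov, H. J. Keisler, *Randomizations of models as metric structures*, arXiv:0901.1583.
- [CJ] L. N. Coregliano, F. G. Jeronimo, *Stable regularity lemmas: efficient algorithms and essentially tight Littlestone bounds*, arXiv:2609.25127.
- [CM] L. N. Coregliano, M. Malliaris, *Countable Ramsey*, arXiv:2203.10396.
- [CS] A. Chernikov, S. Starchenko, *Definable regularity lemmas for NIP hypergraphs*, arXiv:1607.07701.
- [CT1] A. Chernikov, H. Towsner, *Perfect stable regularity lemma and slice-wise stable hypergraphs*, arXiv:2402.07870.
- [CT2] A. Chernikov, H. Towsner, *Averages of hypergraphs and higher arity stability*, arXiv:2508.05839.
- [Go] W. T. Gowers, *Lower bounds of tower type for Szemerédi's uniformity lemma*, Geom. Funct. Anal. 7 (1997).
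- [Gr] A. Grothendieck, *Critères de compacité dans les espaces fonctionnels généraux*, Amer. J. Math. 74 (1952).
- [GSW] L. Gishboliner, A. Shapira, Y. Wigderson, *Is it easy to regularize a hypergraph with easy links?*, arXiv:2506.15582.
- [MP] M. Malliaris, A. Pillay, *The stable regularity lemma revisited*, arXiv:1504.06288.
- [MS] M. Malliaris, S. Shelah, *Regularity lemmas for stable graphs*, Trans. Amer. Math. Soc. 366 (2014).
- [Si] S. Simons, *The iterated limit condition, a Fubini theorem, and weak compactness*, Math. Ann. 176 (1968).
- [TW] C. Terry, J. Wolf, *Irregular triads in 3-uniform hypergraphs*, arXiv:2111.01737.
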